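\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{que}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\supp}{supp}

\title{Generic diffeomorphisms cannot be classified up to topological conjugacy}
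\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smale proposed to classify a residual set of diffeomorphisms of a closed manifold, up to topological conjugacy, by numerical and algebraic invariants. The known anti-classification theorems use degenerate examples and do not exclude this. We show that no residual set of $C^r$ diffeomorphisms has a complete numerical Borel invariant or a Borel classification by countable structures. This holds on every closed surface for $2\le r\le\infty$, and on every closed manifold of higher dimension for $1\le r\le\infty$. On the two-sphere it already holds within an open set of Axiom A diffeomorphisms without cycles. The proof adapts Kunde's inductive construction for circle diffeomorphisms to perturbations near robust heteroclinic intersections, and then applies Hjorth's theory of turbulence.
\end{abstract}

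\section{Introduction}

Much of the modern theory of dynamical systems grew out of a classification problem. Two diffeomorphisms $f,g$ of a closed manifold $M$ are \emph{topologically conjugate} if $Gf=gG$ for some homeomorphism $G$ of $M$. Since arbitrary diffeomorphisms can be very degenerate, Smale proposed to discard a meager subset of $\Diff^r(M)$ and to describe the remaining, \emph{generic}, diffeomorphisms by numerical and algebraic invariants \cite{Sm62,Sm67}. On the circle this can be done, because Morse--Smale diffeomorphisms are open and dense and are classified by finite combinatorial data.

In higher dimensions the first hope was that countably many conjugacy classes would suffice. Smale \cite{Sm66} and Williams \cite{Wi} refuted it by showing that structural stability is not dense. Palis \cite{Pa} then found that a heteroclinic tangency carries a real invariant of conjugacy, a \emph{modulus}. Infinitely many moduli occur in the work of de Melo and van Strien \cite{MS} and of Gonchenko, Shilnikov and Turaev \cite{GST}. These results show that a classification needs many invariants, but not that it is impossible. A sequence of real numbers can be coded by a single real number, so even one \emph{complete numerical invariant} is compatible with them.

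Descriptive set theory provides tools to prove impossibility. Foreman and Gorodetski \cite{FG} showed that topological conjugacy on $\Diff^\infty(M)$ has no complete numerical Borel invariant if $\dim M\geq2$, and that it is not a Borel relation if $\dim M\ge5$. Peng \cite{Pe} showed that for $\dim M\ge 2$ it is not \emph{classifiable by countable structures}. This rules out complete invariants such as countable groups or graphs, taken up to isomorphism. Kunde \cite{Ku} excluded complete numerical invariants for smooth conjugacy of circle diffeomorphisms with a given Liouville rotation number.

All these theorems are proved with non-generic maps. For example, the diffeomorphisms used in \cite{Pe} have open sets of fixed points. Such maps are the ones that Smale meant to discard, so his problem in its original form has remained open. In particular, Gorodetski asks whether the Kupka--Smale diffeomorphisms, which form a residual set, can be classified by complete invariants \cite[Question 1.2]{Open}. Foreman asks for the complexity of conjugacy among Axiom A systems \cite[Question 1.4]{Open}. We show that discarding a meager set does not help, whichever set is chosen.

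\begin{maintheorem}\label{thm:A}
Let $M$ be a closed connected manifold of dimension $d\ge2$. Let $r\in\N\cup\{\infty\}$, with $r\ge2$ if $d=2$. There is a nonempty open set $\U\subset\Diff^r(M)$ with the following property. If $\G$ is residual in some nonempty open subset of $\U$, then every Borel invariant of topological conjugacy on $\G$, with values in the real numbers or in countable structures, takes the same value on uncountably many pairwise non-conjugate elements of $\G$.

In particular, no residual subset of $\Diff^r(M)$ has a complete numerical Borel invariant or is classifiable by countable structures. For $M=\mathbb S^2$, the set $\U$ can be chosen to consist of Axiom A diffeomorphisms without cycles.
\end{maintheorem}

This answers Gorodetski's question in the negative for both kinds of invariants, and it gives a lower bound in Foreman's question. To our knowledge it is the first anti-classification theorem for topological conjugacy that holds on every residual set of diffeomorphisms. The conclusion cannot hold in every open set, since structurally stable diffeomorphisms exist. In Section~\ref{sec:flows} we deduce an analogue for flows. In ergodic theory, the corresponding statement for generic measure-preserving transformations is a theorem of Foreman and Weiss \cite{FW}, whose proof also uses turbulence.

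The plan of the proof comes from \cite{Ku}. There, one of two maps is inserted at each stage of an Approximation by Conjugation scheme, and the later stages are carried out for all earlier choices at once. Changing finitely many choices preserves the conjugacy class, changing infinitely many does not, and a zero--one law finishes the argument, as in Feldman's work \cite{Fe}. The inserted maps are harmless because they commute with a periodic rotation.

Near a generic diffeomorphism we need another supply of harmless choices. We find it where a stable and an unstable lamination almost touch, and the gap between them lies in the basins of a sink and a source. Widening the gap does not change the conjugacy class, and this remains true after any small perturbation. We can therefore impose countably many open and dense conditions along the way. On the other hand, a $C^r$-small change of the gap can greatly change the time that orbits spend near a saddle, so the conjugacy is far from the identity. The same sensitivity underlies the modulus of \cite{Pa}. An unending supply of such gaps comes from Newhouse's thick horseshoes \cite{Ne} on surfaces, and from the blenders of Bonatti and D\'iaz \cite{BD} in higher dimensions.

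Our theorem does not decide whether conjugacy is a Borel relation on some residual set \cite[Question 1.3]{Open}. It also leaves out $C^1$ diffeomorphisms of surfaces, where Moreira's theorem \cite{Mo} stands in the way of Newhouse's mechanism.

\begin{que}
Does Theorem~\ref{thm:A} hold for $d=2$ and $r=1$?
\end{que}

All our choices are made in the wandering set. This suggests a second problem.

\begin{que}
Can generic diffeomorphisms be classified up to conjugacy of their restrictions to the non-wandering set?
\end{que}

\section{Preliminaries}

\subsection{Diffeomorphisms and homeomorphisms}

We write $\N=\{1,2,\dots\}$, and we write compositions as products. We fix a Riemannian distance $\dist$ on $M$ and a complete metric on the Polish group $\Diff^r(M)$. A bijection of $M$ is \emph{supported in} a set $Z$ if it is the identity outside $Z$; it then maps $Z$ onto itself. The flow of a vector field $X$ is denoted by $X^t$.

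A \emph{sink} is a hyperbolic attracting fixed point, and a \emph{source} is a sink of the inverse map. A compact subset of the basin of a sink converges uniformly to the sink, and it stays in the basin after a $C^1$-small perturbation.

\begin{lemma}\label{lem:glue}
Let $Z_1,Z_2,\dots$ be pairwise disjoint subsets of $M$, and let $G_i$ be a homeomorphism of $M$ supported in $Z_i$. Suppose that $\max_x\dist(G_i(x),x)\to0$. Then the map that equals $G_i$ on each $Z_i$, and the identity elsewhere, is a homeomorphism.
\end{lemma}

\begin{proof}
It is a bijection of a compact space, and it is the uniform limit of $G_1\cdots G_n$.
\end{proof}

\begin{definition}
An ordered pair $(f,g)$ of diffeomorphisms is \emph{$\varepsilon$-separated} if there is $x\in M$ such that
\[
\sup_{j\in\Z}\dist(f^j(x),g^j(y))>\varepsilon\quad\text{for every }y\in M.
\]
\end{definition}

\begin{lemma}\label{lem:sep}
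The $\varepsilon$-separated pairs form an open set. If $(f,g)$ is $\varepsilon$-separated, then no homeomorphism $G$ with $Gf=gG$ is uniformly within $\varepsilon$ of the identity.
\end{lemma}

\begin{proof}
By compactness there is $J$ with $\min_y\max_{|j|\le J}\dist(f^j(x),g^j(y))>\varepsilon$. This is an open condition on $(f,g)$. For the second claim, take $y=G(x)$.
\end{proof}

\subsection{Tools from descriptive set theory}

For a countable language $\mathcal L$, let $\operatorname{Mod}(\mathcal L)$ be the Polish space of $\mathcal L$-structures with underlying set $\N$. An \emph{invariant} of an equivalence relation is a map into $\operatorname{Mod}(\mathcal L)$ that sends equivalent points to isomorphic structures. Its values are always considered up to isomorphism. It is \emph{complete} if it sends inequivalent points to non-isomorphic structures. The relation is \emph{classifiable by countable structures} if it has a complete Borel invariant. A real number can be coded in a Borel way by a countable structure, so numerical invariants are a special case.

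Let $c_0\subset\R^\N$ be the group of sequences that tend to $0$. Its action on $\R^\N$ by translation is turbulent, and Hjorth's theorem takes the following form (see \cite[Chapter 3]{Hj} or \cite[Chapter 10]{Gao}).

\begin{theorem}[Hjorth]\label{thm:Hj}
Let $I:\R^\N\to\operatorname{Mod}(\mathcal L)$ be Baire measurable. Suppose that $I(t)\cong I(s)$ whenever $t-s\in c_0$. Then $I$ maps some residual set into a single isomorphism class.
\end{theorem}

\section{Strategy of proof}\label{sec:strategy}

We first isolate the dynamical features that we use. Let $W\subset M$ be a closed box in a coordinate chart. Let $\A^+$ and $\A^-$ be finite families, each consisting of pairwise disjoint compact subsets of $M$. For a diffeomorphism $f$, put
\[
K^\pm(f)=\Big\{x\in W:\ f^{\pm j}(x)\in\bigcup\A^\pm\ \text{for all }j\ge1\Big\}.
\]
The \emph{itinerary} of $x\in K^\pm(f)$ is the sequence of members of $\A^\pm$ that contain $f^{\pm1}(x),f^{\pm2}(x),\dots$. For a finite word $w$, let $K^\pm_w(f)$ be the set of points of $K^\pm(f)$ whose itinerary begins with $w$. These sets are compact and relatively open in $K^\pm(f)$. The \emph{leaf} $L^\pm_f(p)$ is the set of points of $K^\pm(f)$ with the same itinerary as $p$.

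\begin{definition}\label{def:rem}
An open set $\U\subset\Diff^r(M)$ has a \emph{removable connection} if there are $W$, $\A^\pm$ and $\varepsilon>0$ such that every $f\in\U$ has the following properties.
\begin{enumerate}
\item[(U1)] The sets $f^j(W)$, $j\in\Z$, are pairwise disjoint.
\item[(U2)] The set $W\setminus K^+(f)$ lies in the basin of a sink, and $W\setminus K^-(f)$ lies in the basin of a source.
\item[(U3)] If $x\in K^\pm(f)$ and $j\ge1$, then the closed $\varepsilon$-ball around $f^{\pm j}(x)$ lies in a member of $\A^\pm$.
\item[(U4)] There are a point $p\in K^+(f)\cap K^-(f)$, whose closed $2\varepsilon$-ball lies in $\inter W$, and a vector $u\in\R^d$, such that in the chart of $W$
\[
L^+_f(p)\cap L^-_f(p)=\{p\},\qquad L^+_f(p)\cap\big(L^-_f(p)+\sigma u\big)=\emptyset\quad\text{for all }\sigma>0.
\]
\end{enumerate}
\end{definition}

So $K^+$ and $K^-$ meet for every $f\in\U$, although one particular pair of leaves can be pulled apart. Theorem~\ref{thm:A} follows from two propositions, which are proved in Sections~\ref{sec:proof} and~\ref{sec:open}.

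\begin{prop}\label{prop:main}
Let $\U$ have a removable connection with constant $\varepsilon$. Let $\G$ be residual in a nonempty open set $\V_0\subset\U$. Then there are integers $m_n\geq1$ and a continuous map
\[
\Psi:\prod_{n\in\N}\{0,1,\dots,m_n\}\to\G
\]
with the following properties for all sequences $\ba=(a_n)$ and $\bb=(b_n)$.
\begin{enumerate}
\item[(R1)] If $\sup_n|a_n-b_n|<\infty$, then $\Psi(\ba)$ and $\Psi(\bb)$ are topologically conjugate.
\item[(R2)] If $a_n=0$ and $b_n=m_n$ for some $n$, then $(\Psi(\ba),\Psi(\bb))$ is $\varepsilon$-separated.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:open}
For $M$ and $r$ as in Theorem~\ref{thm:A}, some nonempty open set $\U\subset\Diff^r(M)$ of diffeomorphisms isotopic to the identity has a removable connection. For $M=\mathbb S^2$, it can be chosen to consist of Axiom A diffeomorphisms without cycles.
\end{prop}

Property (R2) only excludes conjugacies that are close to the identity. This is enough, because the space of continuous self-maps of $M$ is separable. Given $\Psi$, define a Borel map $\Phi:\R^\N\to\G$ by
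\[
\Phi(t)=\Psi(\ba),\qquad\text{where }a_n=\min\{m_n,\max\{0,\lfloor t_n\rfloor\}\}.
\]

\begin{lemma}\label{lem:Phi}
\begin{enumerate}
\item If $t-s\in c_0$, then $\Phi(t)$ and $\Phi(s)$ are topologically conjugate.
\item Every non-meager subset of $\R^\N$ contains points $t,s$ such that $(\Phi(t),\Phi(s))$ is $\varepsilon$-separated.
\item The preimage under $\Phi$ of every conjugacy class is meager.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from (R1). A non-meager set is dense in some nonempty open set that restricts only finitely many coordinates. So for large $n$ it contains points $t,s$ with $t_n<0$ and $s_n>m_n$. Part 2 now follows from (R2).

For part 3, suppose that $\Phi(t)=G_tfG_t^{-1}$ for a fixed $f$ and all $t$ in a non-meager set, where the $G_t$ are homeomorphisms. Cover $C(M,M)$ by countably many sets of uniform diameter at most $\varepsilon$. One of them contains $G_t$ for a non-meager set of $t$. For any $t,s$ in this set, $G_sG_t^{-1}$ conjugates $\Phi(t)$ to $\Phi(s)$ and is within $\varepsilon$ of the identity. This contradicts part 2 and Lemma~\ref{lem:sep}.
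\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\U$ from Proposition~\ref{prop:open}, and apply Proposition~\ref{prop:main} to $\G$. Let $I$ be a Borel invariant on $\G$. By Lemma~\ref{lem:Phi}(1) and Theorem~\ref{thm:Hj}, the map $I\circ\Phi$ is constant up to isomorphism on a residual set. By Lemma~\ref{lem:Phi}(3), the image of this set under $\Phi$ meets uncountably many conjugacy classes. Finally, a residual subset of $\Diff^r(M)$ meets $\U$ in a residual subset of $\U$.
\end{proof}

\section{Construction of the family}\label{sec:constr}

Fix $\U$, $\V_0$ and $\G$ as in Proposition~\ref{prop:main}. Choose open dense subsets $\mathcal O_n$ of $\V_0$ with $\bigcap_n\mathcal O_n\subset\G$. We obtain $\Psi(\ba)$ as a limit of maps $H_{\ba,n}f$, where
\[
H_{\ba,0}=\operatorname{id},\qquad H_{\ba,n}=H_{\ba,n-1}\,h_{n,a_n},
\]
and the $h_{n,i}$ are $C^\infty$ diffeomorphisms supported in $W$.

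\subsection{Contacts between the laminations}

Let $f\in\U$, and let $k$ be a diffeomorphism supported in $W$. By (U1), we have $(kf)^j=f^j$ and $(kf)^{-j}=f^{-j}k^{-1}$ on $W$ for all $j\ge1$. Hence
\begin{equation}\label{eq:move}
K^+_w(kf)=K^+_w(f),\qquad K^-_v(kf)=k\big(K^-_v(f)\big)
\end{equation}
for all words $w,v$, including the empty word.

\begin{lemma}\label{lem:shadow}
Let $f,g\in\U$. Suppose that $K^+_w(f)\cap K^-_v(f)$ contains a point $x$ whose closed $\varepsilon$-ball lies in $W$, and that $K^+_w(g)\cap K^-_v(g)=\emptyset$. Then $(f,g)$ is $\varepsilon$-separated.
\end{lemma}

\begin{proof}
Suppose that $\dist(f^j(x),g^j(y))\le\varepsilon$ for all $j\in\Z$. Then $y\in W$. By (U3), the points $g^{\pm j}(y)$ and $f^{\pm j}(x)$ lie in the same member of $\A^\pm$ for every $j\ge1$. So $y\in K^+_w(g)\cap K^-_v(g)$, a contradiction.
\end{proof}

We now slide a piece of $K^-$ until the last moment at which it touches a piece of $K^+$.

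\begin{lemma}\label{lem:contact}
Let $\V\subset\U$ be nonempty and open. There are $f\in\V$, words $w,v$, and a $C^\infty$ vector field $X$ supported in $\inter W$ such that:
\begin{enumerate}
\item the set $\Gamma=K^+_w(f)\cap K^-_v(f)$ is nonempty, and the closed $\varepsilon$-ball around each of its points lies in $\inter W$;
\item $K^+_w(f)\cap X^\sigma(K^-_v(f))=\emptyset$ for all sufficiently small $\sigma>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $g\in\V$, and let $p,u$ be given by (U4). Let $X$ be supported in $\inter W$ and equal to $u$ near $p$. As $\sigma\to0$, points of $L^+_g(p)\cap X^\sigma(L^-_g(p))$ can accumulate only at $p$. Near $p$, and for small $\sigma$, the map $X^\sigma$ is the translation by $\sigma u$. So by (U4) there is $s>0$ such that this intersection is empty for $0<\sigma\le s$. We also require $X^\sigma g\in\V$ for $0\le\sigma\le s$.

Let $w,v$ consist of the first $\ell$ letters of the two itineraries of $p$. The compact sets
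\[
E_\ell=\{(\sigma,x)\in[0,s]\times W:\ x\in K^+_w(g)\cap X^\sigma(K^-_v(g))\}
\]
decrease to $\{(0,p)\}$. Fix $\ell$ so large that $\sigma<s$ and $\dist(x,p)<\varepsilon$ on $E_\ell$. Let $\sigma_*$ be the maximum of $\sigma$ on $E_\ell$. By \eqref{eq:move}, the map $f=X^{\sigma_*}g$ has both properties.
\end{proof}

\subsection{Construction of the perturbations}

Each $h_{n,i}$ is a product of a map that fixes $K^+$ and a map that fixes $K^-$. In the proof of (R1), the first factor is pushed into the sink and the second into the source.

\begin{lemma}\label{lem:ind}
For $n\in\N$ there are nonempty open sets $\V_n\subset\U$, compact sets $Z_n^\pm\subset\inter W$, integers $m_n\ge1$, and $C^\infty$ diffeomorphisms
\[
h_{n,i}=\varphi_{n,i}\,\psi_{n,i}\qquad(0\le i\le m_n)
\]
with the following properties. The map $\varphi_{n,i}$ is supported in $Z_n^+$, the map $\psi_{n,i}$ is supported in $Z_n^-$, and $h_{n,0}=\operatorname{id}$. Moreover:
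\begin{enumerate}
\item[(C1)] The set $Z_n=Z_n^+\cup Z_n^-$ is disjoint from $Z_1,\dots,Z_{n-1}$.
\item[(C2)] For each $i$, the closure of $h_{n,i}\V_n$ lies in $\V_{n-1}$.
\item[(C3)] For $f\in\V_n$, we have $Z_n^+\cap K^+(f)=Z_n^-\cap K^-(f)=\emptyset$.
\item[(C4)] For $f\in\V_n$, $x\in M$, $j\ge0$ and $0\le i<m_n$,
\[
\dist\big(f^j\varphi_{n,i}(x),f^j\varphi_{n,i+1}(x)\big)\le2^{-n},\qquad
\dist\big(f^{-j}\psi_{n,i}^{-1}(x),f^{-j}\psi_{n,i+1}^{-1}(x)\big)\le2^{-n}.
\]
\item[(C5)] If $f,f'\in\V_n$, $a_n=0$ and $b_n=m_n$, then $(H_{\ba,n}f,H_{\bb,n}f')$ is $\varepsilon$-separated.
\item[(C6)] For each $\ba$, the set $H_{\ba,n}\V_n$ lies in $\mathcal O_n$ and has diameter at most $2^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the stages before $n$ have been carried out. Let $\mathcal H$ be the finite set of all maps $H_{\ba,n-1}$. By (C2), the set $\V_{n-1}$ lies in all earlier $\V_l$, and $H\V_{n-1}\subset\V_0$ for $H\in\mathcal H$.

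\emph{Step 1: earlier choices do not change the intersections.} We claim that for $H\in\mathcal H$, $g\in\V_{n-1}$ and all words $w,v$,
\begin{equation}\label{eq:same}
K^+_w(Hg)\cap K^-_v(Hg)=K^+_w(g)\cap K^-_v(g).
\end{equation}
By (C1), maps from different stages commute. So $H=\varphi\psi$, where $\varphi$ is a product of maps $\varphi_{l,i}$ and $\psi$ is a product of maps $\psi_{l,i}$, with $l<n$. By (C3), $\varphi$ fixes $K^+(g)$ pointwise and $\psi$ fixes $K^-(g)$ pointwise. By \eqref{eq:move}, the left side of \eqref{eq:same} is therefore
\[
K^+_w(g)\cap\varphi(K^-_v(g))=\varphi\big(K^+_w(g)\cap K^-_v(g)\big)=K^+_w(g)\cap K^-_v(g).
\]

\emph{Step 2: a new contact.} Apply Lemma~\ref{lem:contact} to $\V_{n-1}$, and let $f,w,v,X,\Gamma$ be the result. Since $\Gamma\subset K^+(f)\cap K^-(f)$, condition (C3) shows that $\Gamma$ misses $Z_1,\dots,Z_{n-1}$. Choose a compact neighborhood $N\subset\inter W$ of $\Gamma$ that misses these sets and satisfies
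\begin{equation}\label{eq:N}
N\cap K^+(f)\subset K^+_w(f),\qquad N\cap K^-(f)\subset K^-_v(f).
\end{equation}
Let $Y$ be a $C^\infty$ vector field supported in $N$ and equal to $X$ near $\Gamma$. As $\sigma\to0$, points of $K^+_w(f)\cap Y^\sigma(K^-_v(f))$ can accumulate only on $\Gamma$, and near $\Gamma$ the two flows agree for small times. So there is $\sigma_0>0$ such that
\begin{equation}\label{eq:apart}
K^+_w(f)\cap Y^\sigma(K^-_v(f))=\emptyset\quad\text{and}\quad Y^\sigma f\in\V_{n-1}\qquad\text{for }0<\sigma\le\sigma_0.
\end{equation}

\emph{Step 3: a narrow gap and a wide gap.} By \eqref{eq:move}, \eqref{eq:same}, \eqref{eq:apart} and Lemma~\ref{lem:shadow}, the pair $(Hf,H'Y^{\sigma_0}f)$ is $\varepsilon$-separated for all $H,H'\in\mathcal H$. Separation is an open condition. So there is $\sigma_1\in(0,\sigma_0)$ such that, with $g=Y^{\sigma_1}f$ and $t_0=\sigma_0-\sigma_1$,
\begin{equation}\label{eq:ends}
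(Hg,\,H'Y^{t_0}g)\ \text{ is $\varepsilon$-separated for all }H,H'\in\mathcal H.
\end{equation}

\emph{Step 4: factorization.} The flow of $Y$ preserves $N$. By \eqref{eq:move}, \eqref{eq:N} and \eqref{eq:apart}, the compact set
\[
F=\bigcup_{0\le t\le t_0}Y^t\big(N\cap K^-(g)\big)
\]
is disjoint from $K^+(g)$. Choose a smooth function $\rho$ that equals $1$ near $F$ and $0$ near $K^+(g)$. For $0\le t\le t_0$ put
\[
\varphi_t=(\rho Y)^t,\qquad\psi_t=\varphi_t^{-1}Y^t.
\]
The maps $\varphi_t$ are supported in $Z_n^+=\supp(\rho Y)$, which misses $K^+(g)$. There is an open neighborhood $O$ of $N\cap K^-(g)$ such that $\rho=1$ on $Y^t(O)$ for all $t\in[0,t_0]$. On $O$ we have $\varphi_t=Y^t$. So the maps $\psi_t$ are supported in $Z_n^-=N\setminus O$, which misses $K^-(g)$. Both sets $Z_n^\pm$ lie in $N$, so (C1) holds.

\emph{Step 5: subdivision.} By (U2), the compact set $Z_n^+$ lies in the basin of a sink of $g$. Choose an open neighborhood $V$ of this sink, of diameter less than $2^{-n}$, and an integer $J$, such that
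\begin{equation}\label{eq:trap}
g(\overline V)\subset V,\qquad g^J(Z_n^+)\subset V.
\end{equation}
Put $\varphi_{n,i}=\varphi_{it_0/m_n}$ and $\psi_{n,i}=\psi_{it_0/m_n}$, so that $h_{n,i}=Y^{it_0/m_n}$. If $m_n$ is large, the first inequality in (C4) holds strictly for $g$ and all $j\le J$. These finitely many inequalities, and \eqref{eq:trap}, remain true for all diffeomorphisms near $g$. The inequality for $j>J$ then follows: the two points lie in $V$ if $x\in Z_n^+$, and they coincide otherwise. The same argument, with $g^{-1}$, $Z_n^-$ and the source, gives the second inequality after enlarging $m_n$.

\emph{Step 6: genericity.} Let $\V'$ be a small open neighborhood of $g$. Then (C4) holds on $\V'$ by Step 5, (C2) by \eqref{eq:apart}, and (C5) by \eqref{eq:ends}. Condition (C3) holds for $g$, and it is open by compactness of $Z_n^\pm$ and of the members of $\A^\pm$.

Left multiplication by $H_{\ba,n}$ is a homeomorphism of $\Diff^r(M)$ that maps $\V'$ into $\V_0$. There are only finitely many maps $H_{\ba,n}$. Hence the set
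\[
\V'\cap\bigcap_{\ba}H_{\ba,n}^{-1}\mathcal O_n
\]
is open and dense in $\V'$. Any sufficiently small open ball in it can serve as $\V_n$.
\end{proof}

\subsection{Convergence}

By (C2), the closure of $H_{\ba,n}\V_n$ lies in $H_{\ba,n-1}\V_{n-1}$. By (C6) and completeness, we can define $\Psi$ by
\begin{equation}\label{eq:Psi}
\{\Psi(\ba)\}=\bigcap_{n\in\N}H_{\ba,n}\V_n.
\end{equation}
Condition (C6) also shows that $\Psi$ is continuous and takes its values in $\G$.

From now on let $f=\Psi(0,0,\dots)$. Since $f$ lies in every $\V_n$, we have $\Psi(\ba)=\lim_nH_{\ba,n}f$. By (C1), this means
\begin{equation}\label{eq:form}
\Psi(\ba)=\begin{cases}\varphi_{n,a_n}\psi_{n,a_n}f&\text{on }f^{-1}(Z_n),\ n\in\N,\\ f&\text{elsewhere.}\end{cases}
\end{equation}

\section{Proof of Proposition \ref{prop:main}}\label{sec:proof}

Property (R2) is immediate from (C5) and \eqref{eq:Psi}.

For (R1), we may assume that $|a_n-b_n|\le1$ for all $n$, because two sequences at bounded distance are joined by finitely many such steps. By (U1) and (C1), the sets $f^j(Z_n)$, for $j\in\Z$ and $n\in\N$, are pairwise disjoint. Define a homeomorphism supported in $f^j(Z_n)$ by
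\[
G_{j,n}=\begin{cases}
f^j\,\varphi_{n,b_n}\varphi_{n,a_n}^{-1}\,f^{-j}&\text{if }j\ge0,\\[2pt]
f^j\,\psi_{n,b_n}^{-1}\psi_{n,a_n}\,f^{-j}&\text{if }j<0.
\end{cases}
\]
By (C4), the map $G_{j,n}$ moves every point by at most $2^{-n}$. It is supported in $f^j(Z_n^+)$ for $j\ge0$, and in $f^j(Z_n^-)$ for $j<0$. For fixed $n$, the diameters of these sets tend to $0$ as $|j|\to\infty$, by (C3) and (U2). So for each $\delta>0$, only finitely many $G_{j,n}$ move some point by more than $\delta$. By Lemma~\ref{lem:glue}, they combine to a homeomorphism $G$ of $M$.

We check that $G\Psi(\ba)=\Psi(\bb)G$. The map $G$ preserves each set $f^j(Z_n)$. On $f^{-1}(Z_n)$, formula \eqref{eq:form} gives
\begin{align*}
G\,\Psi(\ba)&=\varphi_{n,b_n}\varphi_{n,a_n}^{-1}\,\varphi_{n,a_n}\psi_{n,a_n}f=\varphi_{n,b_n}\psi_{n,a_n}f,\\
\Psi(\bb)\,G&=\varphi_{n,b_n}\psi_{n,b_n}f\,f^{-1}\psi_{n,b_n}^{-1}\psi_{n,a_n}f=\varphi_{n,b_n}\psi_{n,a_n}f.
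\end{align*}
Outside $\bigcup_nf^{-1}(Z_n)$, both $\Psi(\ba)$ and $\Psi(\bb)$ equal $f$. There we have $Gf=fG$, because $G_{j+1,n}f=fG_{j,n}$ for $j\ne-1$. This proves (R1). \qed

\section{Proof of Proposition \ref{prop:open}}\label{sec:open}

\subsection{The general scheme}

Take two closed balls $B^+,B^-$ with disjoint interiors in an oriented connected open subset of $M$. We identify them with convex bodies in $\R^d$ by orientation-preserving charts. Below we specify a box $W\subset\inter B^+\setminus e^+(B^+)$ and orientation-preserving $C^\infty$ embeddings
\[
e^\pm:B^\pm\to\inter B^\pm,\qquad\tau:W\to\inter B^-\setminus e^-(B^-),
\]
each defined on a neighborhood of its domain. The balls $B^+$, $e^-(B^-)$, $\tau(W)$ are pairwise disjoint, and so are $e^+(B^+)$, $B^-$, $W$. By the disc theorem \cite[Section 8.3]{Hi}, there is $f_0\in\Diff^\infty(M)$, isotopic to the identity, with
\[
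f_0=e^+\text{ near }B^+,\qquad f_0^{-1}=e^-\text{ near }B^-,\qquad f_0^{-1}=\tau\text{ near }W.
\]
The set $\U$ will be a small neighborhood of $f_0$. For $f\in\U$ we have $f(B^+)\subset B^+$ and $W\subset B^+\setminus f(B^+)$, which gives (U1).

In each example there are also compact sets $T^\pm\subset B^\pm$ with $e^\pm(T^\pm)\subset\inter T^\pm$, $W\subset\inter T^+$ and $\tau(W)\subset\inter T^-$. The map $e^\pm$ has a sink in $\inter T^\pm$ outside $\bigcup\A^\pm$. Let $N^\pm$ be the compact set of points of $T^\pm$ that are not attracted to this sink. We will have
\begin{equation}\label{eq:inside}
e^\pm(N^\pm)\subset\inter\bigcup\A^\pm,\qquad\tau(W)\subset\inter\bigcup\A^-.
\end{equation}

These conditions imply (U2) and (U3). Indeed, for $f$ near $f_0$, define $N_f^\pm$ in the same way, using $f^{\pm1}$ and the continuation of the sink. Then $f^{\pm1}(N_f^\pm)\subset N_f^\pm$, and $N_f^\pm$ lies in a small neighborhood of $N^\pm$. So $f^{\pm1}(N_f^\pm)$ lies in a fixed compact subset of $\inter\bigcup\A^\pm$. Likewise $f^{-1}(W)$ lies in a fixed compact subset of $\inter\bigcup\A^-$. It follows that
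\[
K^+(f)=W\cap N_f^+,\qquad K^-(f)=W\cap f(N_f^-),
\]
and that (U2) and (U3) hold for all small $\varepsilon$. It remains to give the examples and to check (U4).

Both examples use Smale's horseshoe \cite{Sm67}, with the following constants. Let $\lambda=2.1$ and $\eta=0.01$, and in coordinates $(x,z)$ put
\[
R_0=[-\eta,\lambda^{-1}+\eta]\times[-1,1],\qquad R_1=[1-\lambda^{-1}-\eta,1+\eta]\times[-1,1].
\]
Let $D$ be a smooth convex disc obtained by attaching two caps to the sides of $Q=[-\eta,1+\eta]\times[-1,1]$. The horseshoe map is an orientation-preserving embedding $S:D\to\inter D$ with
\[
S(x,z)=\Big(\lambda x,\frac z4-\frac12\Big)\ \text{ on }R_0,\qquad
S(x,z)=\Big(\lambda(1-x),\frac12-\frac z4\Big)\ \text{ on }R_1.
\]
It maps the strip between $R_0$ and $R_1$ into the right cap, and both caps into the left cap. The left cap is attracted to a sink $q_*$. We arrange that $S(q)=(q+q_*)/2$ on a small round disc $E$ centered at $q_*$.

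The points not attracted to $q_*$ form the set $C\times[-1,1]$. Here $C\subset[0,1]$ is the central Cantor set with ratio $\lambda^{-1}$, whose thickness is $1/(\lambda-2)=10$. We put $C_0=C\cap[0,\lambda^{-1}]$ and $J_0=[-\eta/2,\lambda^{-1}+\eta/2]$.

\subsection{Surfaces}

Let $d=2$ and $r\ge2$. Take $B^\pm=T^\pm=D$, $e^\pm=S$ and $\A^\pm=\{R_0,R_1\}$, in the respective charts. Put
\[
W=J_0\times[-\eta,\eta],\qquad\tau(x,z)=(x-z^2,z).
\]
Then \eqref{eq:inside} holds. The leaves of $K^+(f_0)$ are the segments $x=c$, and those of $K^-(f_0)$ are the parabolas $x=c+z^2$, with $c\in C_0$. The two families are tangent along $z=0$, and both cut this line in $C_0$.

We use Newhouse's theory of persistent tangencies \cite{Ne}, \cite[Chapters 4 and 6, Appendix 1]{PT}. It gives the following for all $f$ that are $C^2$-close to $f_0$. The leaves of $K^\pm(f)$ are graphs over $|z|\le\eta$, uniformly $C^2$-close to the leaves for $f_0$. The two laminations extend to $C^1$ foliations, which are tangent along a $C^1$ curve close to $z=0$. The laminations cut this curve in two Cantor sets that are close to $C_0$ and have thickness close to that of $C_0$. The product of the thicknesses exceeds $1$, and neither set lies in a gap of the other. By the gap lemma, the two sets have a common point $p$.

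The point $p$ is close to $C_0\times\{0\}$, so its distance from $\partial W$ is bounded below. Its leaves $L_f^\pm(p)$ are graphs $x=\gamma^\pm(z)$ that are tangent at $p$, and $\gamma^--\gamma^+$ is strictly convex. Hence $\gamma^-\ge\gamma^+$, with equality only at $p$. This is (U4) with $u=(1,0)$.

If $M=\mathbb S^2$, take $B^+$ and $B^-$ to be the two hemispheres. The non-wandering set of $f_0$ then consists of a source and a horseshoe in $B^-$, and a horseshoe and a sink in $B^+$. There are no cycles, since $f_0(B^+)\subset\inter B^+$. By Smale's $\Omega$-stability theorem \cite{Sm70}, all nearby diffeomorphisms satisfy Axiom A and have no cycles.

\subsection{Higher dimensions}

Let $d\ge3$ and $r\ge1$. We put a blender in $B^+$, in such a way that all other points of $B^+$ go to a single sink. In $B^-$ we only need one saddle.

\emph{The map $e^+$.} Let $B^+=T^+=D\times[-11,11]\times[-1,1]^{d-3}$, with coordinates $(q,y,z')$ and $q=(x,z)$. Choose smooth functions as follows:
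\begin{itemize}
\item $\beta:D\to[0,1]$ is supported in $E$ and equals $1$ near $q_*$;
\item $c:D\to[-1,1]$ equals $1$ on $R_0$ and $-1$ on $R_1$;
\item $\xi:\R\to(-10,10)$ has positive derivative, and $\xi(y)=3y/2$ for $|y|\le6$;
\item $\kappa:\R\to(0,1]$ equals $1$ on $[-6,6]$, and $q_*+\kappa(y)(D-q_*)\subset E$ for $|y|\ge7$.
\end{itemize}
Define
\[
e^+(q,y,z')=\Big(q_*+\kappa(\hat y)\big(S(q)-q_*\big),\ \hat y,\ \frac{z'}2\Big),\qquad
\hat y=(1-\beta(q))\big(\xi(y)+c(q)\big)+\beta(q)\frac y2.
\]
This map first changes $y$ for fixed $q$, and then changes $q$ and $z'$ for fixed $\hat y$. So it is an orientation-preserving embedding, and its image lies in $\inter B^+$.

If the coordinate $q$ of an orbit enters $E$, then the orbit converges to the sink $(q_*,0,0)$. Consider an orbit for which this never happens. As long as $2<|y|\le6$, the quantity $|y|-2$ grows by a factor of at least $3/2$ at each step. If $|y|\ge6$, then $|\hat y|\ge8$, and $q$ is sent into $E$. Hence $|y|\le2$ along the whole orbit. The coordinate $q$ therefore follows an orbit of $S$ in $C\times[-1,1]$. So the condition on $e^+$ in \eqref{eq:inside} holds for
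\[
\A^+=\{\widehat R_0,\widehat R_1\},\qquad\widehat R_i=R_i\times[-3,3]\times[-1,1]^{d-3}.
\]
On $\widehat R_i$ the map $e^+$ is affine, with diagonal linear part. It expands $x$ by $\lambda$, it sends $y$ to $3y/2+(-1)^i$, and it contracts $\zeta=(z,z')$ by a factor of at most $1/2$. We take $W=J_0\times[-\eta,\eta]^{d-1}\subset\widehat R_0$. This box misses $e^+(B^+)$, because points of $e^+(B^+)$ with $|y|\le6$ have $q\in S(D)$.

\emph{The maps $e^-$ and $\tau$.} Let $B^-$ be the ball of radius $3$ in $\R^d$, and let $T^-$ be the shell of radii $\varrho\in[1/2,3]$. Let $e^-$ be the time-one map of a smooth flow which, on $T^-$, is the product of $\dot\varrho=1-\varrho$ with a hyperbolic north--south flow on $\mathbb S^{d-1}$. On the unit sphere, the south pole is a sink and the north pole is a saddle. The set $N^-$ is the radial segment through the north pole, and it lies in the one-dimensional stable manifold of the saddle. Let the only member of $\A^-$ be the closed northern half of $T^-$. Let $\tau$ map $W$ onto a thin tube around a piece of $N^-$ in $2<\varrho<3$, with $\tau^{-1}(N^-)$ equal to the axis $y=0$, $\zeta=0$. Then \eqref{eq:inside} holds.

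Let $f$ be $C^1$-close to $f_0$. Backward orbits in $N_f^-$ stay close to $N^-$, so after a bounded time they remain near the saddle. By the stable manifold theorem, $K^-(f)$ is therefore the graph of a $C^1$-small function $x\mapsto(y,\zeta)$ on $J_0$. It is a single leaf.

\emph{The intersection point.} The following is the usual blender argument \cite{BD}. We use maximum norms. Call a curve \emph{admissible} if it is the graph of a $\frac1{10}$-Lipschitz function $x\mapsto(y,\zeta)$ on $[-\eta/2,1+\eta/2]$, with $|y|\le3/2$ and $|\zeta|\le1$.

Suppose that an admissible curve has $y\le0$ at $x=1/2$. Then $-3/2\le y\le0.1$ on the whole curve. The map $e^+$ sends the part of the curve in $\widehat R_0$ to a graph over an interval that contains $[-\lambda\eta/2,1+\lambda\eta/2]$. On this graph $|y|\le5/4$ and $|\zeta|\le3/4$, and its Lipschitz constant is at most $\frac{3}{2\lambda}\cdot\frac1{10}<\frac1{10}$. If $y>0$ at $x=1/2$, the same holds with $\widehat R_1$. All these bounds leave a uniform margin. So for $f$ that is $C^1$-close to $f_0$, every admissible curve has a subarc in $\widehat R_0$ or $\widehat R_1$ that $f$ maps onto an admissible curve. The image of $K^-(f)$ also contains an admissible curve.

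By compactness, some $p\in K^-(f)$ has its whole forward orbit in $\widehat R_0\cup\widehat R_1$. Thus $p\in K^+(f)$. Since $p$ is close to $N^+$ and to the axis of $W$, its distance from $\partial W$ is bounded below.

\emph{Removability.} The difference $(\Delta x,\Delta y,\Delta\zeta)$ of two points of $L^+_f(p)$ satisfies
\[
|(\Delta x,\Delta y)|\le|\Delta\zeta|.
\]
Indeed, the two orbits always lie in a common convex box $\widehat R_i$. The opposite inequality would persist under iteration, and $|(\Delta x,\Delta y)|$ would grow exponentially.

Let $u$ be the unit vector in the $y$-direction. Suppose that $p'\in K^-(f)$ and $p'+\sigma u\in L^+_f(p)$, and write $p'-p=(\Delta x,\Delta y,\Delta\zeta)$. Then
\[
|(\Delta x,\Delta y+\sigma)|\le|\Delta\zeta|\le\tfrac1{10}|\Delta x|.
\]
So $\Delta x=0$, which gives $p'=p$ and $\sigma=0$. This is (U4), and the proof of Proposition~\ref{prop:open} is complete. \qed

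\section{Flows}\label{sec:flows}

Two vector fields are \emph{topologically equivalent} if some homeomorphism maps the oriented orbits of one onto those of the other. On closed orientable surfaces, an open and dense set of vector fields meets only countably many equivalence classes, by Peixoto's theorem \cite{Px}. From dimension three on, generic classification can fail.

\begin{maintheorem}\label{thm:B}
Let $M$ be a closed connected manifold of dimension at least two. Topological equivalence is not classifiable by countable structures on any residual set of $C^\infty$ vector fields on $M\times\mathbb S^1$.
\end{maintheorem}

\begin{proof}
Take $\U\subset\Diff^\infty(M)$ from Proposition~\ref{prop:open}, and let $\theta\in\R/\Z$ be the circle coordinate. Let $\mathcal W$ be the open set of vector fields $X$ with $d\theta(X)>0$ whose return map $P(X)$ to $M\times\{0\}$ lies in $\U$. It is nonempty because the elements of $\U$ are isotopic to the identity.

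The map $P$ is continuous, and we check that it is open. Write the orbits of $X$ as $\theta\mapsto(F_\theta(x),\theta)$, with $F_0=\operatorname{id}$ and $F_1=P(X)$. For $g$ close to $P(X)$, choose a $C^\infty$-small isotopy $k_\theta$ from the identity to $P(X)^{-1}g$ that is constant near $\theta=0$ and near $\theta=1$. The curves $\theta\mapsto(F_\theta k_\theta(x),\theta)$ are the orbits of a vector field close to $X$ whose return map is $g$.

Let $\mathcal R\subset\mathcal W$ be a dense $G_\delta$ set. Since $P$ is continuous and open, preimages of meager sets are meager. The analytic set $P(\mathcal R)$ has the Baire property, so it is residual in the open set $P(\mathcal W)$. Apply Proposition~\ref{prop:main} to $\G=P(\mathcal R)$, and let $\Phi$ be as in Lemma~\ref{lem:Phi}. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke} gives a Baire measurable map $t\mapsto X_t\in\mathcal R$ with $P(X_t)=\Phi(t)$. If $t-s\in c_0$, then the return maps are conjugate, so $X_t$ and $X_s$ are equivalent. By Theorem~\ref{thm:Hj}, it remains to show that the $X_t$ cannot all be equivalent for $t$ in a non-meager set.

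Suppose that they are. Passing to a non-meager subset, we may assume that all their orbits, viewed as maps from $\theta$ to $M$, have a common Lipschitz constant $\Lambda$. Choose $\delta\in(0,1/4)$ with $(1+\Lambda)\delta\le\varepsilon$. As in Lemma~\ref{lem:Phi}(3), we may also assume that any two of these fields are related by an equivalence within $\delta$ of the identity.

Take two of them, $X_t$ and $X_s$, and an orbit $(x_j)$ of $\Phi(t)$. Lift everything to $M\times\R$. The equivalence maps the $X_t$-orbit through the points $(x_j,j)$ to an $X_s$-orbit that passes within $\delta$ of each of them. This orbit crosses the level $\theta=j$ within $(1+\Lambda)\delta\le\varepsilon$ of $x_j$, and the crossing points form an orbit of $\Phi(s)$. So no pair $(\Phi(t),\Phi(s))$ from our non-meager set is $\varepsilon$-separated. This contradicts Lemma~\ref{lem:Phi}(2).
\end{proof}

\end{document}
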